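\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\var}{\operatorname{Var}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Ergodic and non-ergodic cocycles over IETs]
{Ergodic and non-ergodic cocycles over interval exchanges and
extensions of multivalued Hamiltonian flows}
\author{Claude}
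\date{Autonomous unpublished manuscript}

\begin{abstract}
Over almost every interval exchange transformation, a real cocycle
with zero mean is shown to be ergodic if it has logarithmic or
integrable power singularities, or if it is piecewise absolutely
continuous with a non-zero sum of jumps. In the second case an explicit
spacing condition on the base suffices. This yields ergodic extensions
of typical multivalued Hamiltonian flows, with or without saddle loops,
and with no invariant distribution other than the mean required to
vanish. Some condition on the base is needed: we construct a uniquely
ergodic interval exchange over which $x-1/2$ is not ergodic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Consider an ergodic automorphism $T$ of a probability space $(X,\mu)$
and a measurable function $\varphi:X\to\R^\ell$. The ergodic sums
$\varphi^{(n)}$, $n\in\Z$, are determined by $\varphi^{(0)}=0$ and
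$\varphi^{(n+1)}=\varphi^{(n)}+\varphi\circ T^n$. They describe the
iterates of the \emph{skew product}
\[T_\varphi(x,y)=(Tx,y+\varphi(x)),\qquad (x,y)\in X\times\R^\ell,\]
which preserves the product of $\mu$ and the Lebesgue measure. The
cocycle $\varphi$ is called \emph{recurrent} if $T_\varphi$ is
conservative and \emph{ergodic} if $T_\varphi$ is ergodic. Below all
cocycles have zero mean, and $\ell=1$ unless stated otherwise.

Over irrational rotations, ergodicity is known for piecewise smooth
functions with a non-zero sum of jumps \cite{Pa} and for functions with
a logarithmic singularity \cite{FrL,FaL}. For power singularities,
Dolgopyat and Fayad \cite{DF} asked whether ergodic examples exist.

Over interval exchange transformations (IETs) the Denjoy--Koksma
inequality fails. Conze and Fr\k{a}czek \cite{CF} proved that piecewise
linear cocycles with non-zero slope are ergodic over IETs of periodic
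type, a countable class, and deduced the ergodicity of some extensions
of multivalued Hamiltonian flows. Berk, Trujillo and Wu \cite{BTW}
showed that $x-1/2$ is ergodic over every ergodic \emph{symmetric} IET.
Typical step functions are treated in \cite{CR,ABT}. Fr\k{a}czek and
Ulcigrai \cite{FU} obtained ergodicity over almost every IET for
symmetric logarithmic singularities, which correspond to flows without
saddle loops, provided that $g$ invariant distributions vanish ($g$ is
the genus). Anti-symmetric singular cocycles over symmetric IETs are
studied in \cite{BTU,BFT}. Berk, Fr\k{a}czek and Trujillo
\cite[Section 2]{BFT} conjectured that ergodicity persists for flows with
saddle loops, again when the distributions vanish, and proved it for
flows of hyperelliptic type with one saddle.

We remove the assumptions of periodicity, of symmetry and of vanishing
of distributions. Let $\min\cp_n$ be the length of the shortest interval
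cut out by the discontinuities of the first $n$ iterates of $T$. Our
first result (Theorem~\ref{thm:slope}) is that every piecewise absolutely
continuous cocycle with a non-zero sum of jumps is ergodic over every
minimal IET such that
\begin{equation}\label{A}\tag{A}
\limsup_{N\to\infty}\frac1{\log N}\sum_{n\le N}\min\cp_n>0 .
\end{equation}
This covers IETs of periodic type and almost all IETs. The second result
(Theorem~\ref{thm:sing}) is that, over almost every IET, every cocycle
with logarithmic singularities, or with power singularities of exponent
less than $1$, is ergodic. The coefficients are arbitrary, apart from a
normalization which excludes coboundaries. For rotations this answers
the question of \cite{DF}, and for exponents greater than $1$ ergodicity
can fail \cite{BK}. For flows we obtain Theorem~\ref{thm:flow}, which
contains \cite[Theorem 6.10]{CF} and proves the conjecture of \cite{BFT}
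for almost every flow.

In view of \cite{Pa} and \cite{BTW} one would like to replace \eqref{A}
by the mere ergodicity of $T$. This is impossible. We construct a
uniquely ergodic IET with $\min\cp_n\ge c/(n\log^2n)$ over which $x-1/2$
is not ergodic (Theorem~\ref{thm:ex}), and a corresponding smooth flow in
genus two. We do not know whether \eqref{A} can be weakened to
$\limsup n\min\cp_n>0$. Bounded cocycles with zero sum of jumps, which
include coboundaries, are not considered.

As in \cite{CF}, essential values are produced by moving a point which
returns with a small ergodic sum inside an interval of continuity. The
difficulty is to find returns at times when such an interval is
available. This was done for typical step functions by Chaika and
Robertson \cite{CR} and by Argentieri, Berk and Trujillo \cite{ABT},
whose use of sublinear growth to force returns is the closest precedent
of our method. We show, by an inequality of Kraft type, that returns
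occur at a \emph{positive proportion of all dyadic scales}. Any property
that holds at most scales can then be imposed on them.

Section~\ref{sec:prelim} collects the facts on IETs and essential values
that we need; those on IETs are proved in the appendix.
Section~\ref{sec:crit} contains the criterion for ergodicity. It is
applied to cocycles in Sections~\ref{sec:ac} and \ref{sec:sing} and to
flows in Section~\ref{sec:flow}. The non-ergodic examples are in
Section~\ref{sec:ex}. Statements of \cite{CF} are numbered as in its arXiv
version.

\section{Preliminaries}\label{sec:prelim}

\subsection{Interval exchange transformations}
Let $T=T_{(\pi,\lambda)}$ exchange the intervals
$I_\alpha=[l_\alpha,r_\alpha)$, $\alpha\in\mathcal A$, of $I=[0,1)$. We
write $\widehat T$ for its left-continuous version on $(0,1]$ and $\mu$
for the Lebesgue measure. The IET is \emph{minimal} if all forward orbits
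are dense. This follows from Keane's condition: $T^ml_\alpha\ne l_\beta$
for $m\ge1$ and $l_\beta\neq0$. ``Almost every IET'' means every
irreducible $\pi$ and Lebesgue almost every $\lambda$.

Let $\cp_n$ be the partition of $I$ into left-closed intervals
(\emph{atoms}) by the points $T^{-i}l_\alpha$, $0\le i<n$. Then $T$
translates each atom of $\cp_{n+1}$ into an atom of $\cp_n$. The extreme
lengths of the atoms are denoted by $\min\cp_n$ and $\max\cp_n$.

\subsection{Spacing of discontinuities}
For a minimal $T$ put
\[e_k=2^k\min\cp_{2^k}.\]
Since $\cp_n$ has at least $n$ atoms, $e_k\le1$. Since $\min\cp_n$ is
non-increasing, \eqref{A} is equivalent to
$\limsup_K\frac1K\sum_{k<K}e_k>0$. For IETs of periodic type
$\inf e_k>0$, see \cite[Proposition 3.3]{CF}. Conditions of this kind
were introduced by Boshernitzan \cite{Bo}.

An interval of integers $(k,l]$ will be called \emph{good} if
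$e_{k+1}+\dots+e_l>4$.

\begin{lemma}\label{lem:hit}
If $T$ is minimal and $(k,l]$ is good, then every orbit segment of
length $2^l$ meets every atom of $\cp_{2^k}$, and
$\max\cp_{2^{l+1}}\le2^{-k}$.
\end{lemma}

\begin{proposition}\label{prop:ae}
Almost every IET satisfies Keane's condition and has the following
property. Given $R\ge1$ and $\delta>0$, there is $\vep>0$ such that for
all $k$ outside a set of upper density at most $\delta$:
\begin{itemize}
\item[(a)] $e_k\ge\vep$;
\item[(b)] if $x\in I_\alpha$, $T^mx\in I_\beta$, $1\le m\le2^{k+1}$, and
both $u=x-l_\alpha$ and $v=T^mx-l_\beta$ are at most $R2^{-k}$, then
$|u-v|\ge\vep2^{-k}$, unless $m=1$ and $Tl_\alpha=l_\beta=0$;
\item[(c)] the same holds for $u=r_\alpha-x$ and $v=r_\beta-T^mx$, unless
$m=1$ and $\widehat Tr_\alpha=r_\beta=1$.
\end{itemize}
In particular almost every IET satisfies \eqref{A}.
\end{proposition}

\subsection{Growth of BV cocycles}
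Power bounds for ergodic sums over typical IETs go back to Zorich
\cite{Zo}. Along a subsequence, \eqref{A} is enough for such a bound.

\begin{theorem}\label{thm:growth}
Let $T$ be minimal and satisfy \eqref{A}. There are $\theta<1$ and
infinitely many powers $N$ of $2$ such that
\[\max_{0\le n\le N}\|\varphi^{(n)}\|_{\sup}\le N^\theta\var\varphi\]
for all $\varphi:I\to\R$ of bounded variation with zero mean. In
particular $T$ is uniquely ergodic.
\end{theorem}

The last three statements are proved in Appendix~\ref{app}.

\subsection{Essential values}
Let $T$ be ergodic and $\varphi:X\to\R^\ell$. We say that $B\subset X$
\emph{avoids} $\ck\subset\R^\ell$ if
\[\mu(B\cap T^{-n}B\cap\{\varphi^{(n)}\in\ck\})=0\quad\text{for all }n\in\Z.\]
A vector is an \emph{essential value} if none of its neighbourhoods is
avoided by a set of positive measure. We use the following facts from
\cite{Sch}. The essential values form a closed subgroup $E(\varphi)$,
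equal to the group of periods of the $T_\varphi$-invariant functions. So
$\varphi$ is ergodic if and only if $E(\varphi)=\R^\ell$. Every compact
set disjoint from $E(\varphi)$ is avoided by some set of positive
measure \cite[Proposition 3.8]{Sch}.

\begin{lemma}\label{lem:cover}
If $\ck$ is compact and disjoint from $E(\varphi)$, then $X$ has, modulo
a null set, a countable partition into sets which avoid $\ck$.
\end{lemma}

\begin{proof}
For small $\eta$ the closed $\eta$-neighbourhood of $\ck$ is avoided by
some $B_0$ with $\mu(B_0)>0$. Let $j\ge0$, let $Q$ be a cube of diameter
less than $\eta$, and put $B=T^{-j}B_0\cap\{\varphi^{(j)}\in Q\}$. If
$x,T^nx\in B$, then $T^jx,T^{n+j}x\in B_0$ and
\[|\varphi^{(n)}(T^jx)-\varphi^{(n)}(x)|
=|\varphi^{(j)}(T^nx)-\varphi^{(j)}(x)|<\eta .\]
So $B$ avoids $\ck$, as do its subsets. By ergodicity, countably many
such sets cover almost all of $X$.
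\end{proof}

\section{Recurrence at many scales and ergodicity}\label{sec:crit}

\subsection{Counting the scales of return}
For a finite set $A\subset\Z$ and $i\in A$, let $\nu_A(i)$ be the number
of integers $k\ge0$ such that $2^k\le|i-j|<2^{k+1}$ for some $j\in A$.

\begin{lemma}\label{lem:kraft}
$\sum_{i\in A}4^{-\nu_A(i)}\le1$.
\end{lemma}

\begin{proof}
We use induction on $\#A$, the case $\#A\le1$ being clear. Let $d>0$ be
the diameter of $A$. Split $A$ into at most four parts of diameter at
most $d/4$, and let $i$ belong to the part $A'$. Some $j\in A$ has
$|i-j|\ge d/2$. The corresponding $k$ satisfies $2^k>d/4$, so it is not
counted in $\nu_{A'}(i)$. Hence $\nu_A(i)\ge\nu_{A'}(i)+1$, and each part
contributes at most $1/4$.
\end{proof}

Let $Z_N(x)$ be the number of cubes $v+[0,1)^\ell$, $v\in\Z^\ell$, which
meet $\{\varphi^{(n)}(x):0\le n<N\}$.

\begin{definition}
A cocycle $\varphi:X\to\R^\ell$ has \emph{small range} if there is
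$\theta<1$ such that
\begin{equation}\label{eq:range}
\int Z_{2^K}\,d\mu\le2^{\theta K}\quad\text{for infinitely many }K.
\end{equation}
\end{definition}

For $B\subset X$ and $\eta>0$, let $W_k(B,\eta)$ be the set of $x\in B$
for which there is $n$ with $2^k\le|n|<2^{k+1}$, $T^nx\in B$ and
$|\varphi^{(n)}(x)|<\eta$.

\begin{proposition}\label{prop:ret}
Let $\mu(B)>0$ and $\eta>0$. There is $C$ such that, for every $K$ as in
\eqref{eq:range},
\[\sum_{k<K}\mu(W_k(B,\eta))\ge\frac{1-\theta}2\,\mu(B)K-C .\]
In particular, a cocycle with small range is recurrent.
\end{proposition}

\begin{proof}
Put $N=2^K$ and $\nu=\sum_{k<K}\chi_{W_k(B,\eta)}$. Cut each unit cube
into $C_\eta$ pieces of diameter less than $\eta$. For given $x$, sort the
times $0\le i<N$ with $T^ix\in B$ according to the piece containing
$\varphi^{(i)}(x)$. This gives at most $C_\eta Z_N(x)$ classes. If $i,j$
lie in the same class $A$, then $|\varphi^{(j-i)}(T^ix)|<\eta$. So
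$\nu(T^ix)\ge\nu_A(i)$, and Lemma~\ref{lem:kraft} gives
\[\sum_{0\le i<N}\chi_B(T^ix)\,4^{-\nu(T^ix)}\le C_\eta Z_N(x).\]
Integrating, we get $\int_B4^{-\nu}d\mu\le C_\eta2^{-(1-\theta)K}$. By
Jensen's inequality,
\[\frac1{\mu(B)}\int_B\nu\,d\mu\ge\frac{1-\theta}2K-\log_4\frac{C_\eta}{\mu(B)}.
\qedhere\]
\end{proof}

\subsection{A criterion for ergodicity}
From now on $T$ is an IET.

\begin{definition}
A cocycle $\varphi:I\to\R^\ell$ \emph{shears} if for all $\delta,b>0$
there are $0<\eta<b$, $\kappa>0$ and measurable sets $G_k\subset I$ such
that
\[\limsup_{K\to\infty}\frac1K\sum_{k<K}\mu(I\setminus G_k)\le\delta\]
and the following holds. If $x\in G_k$ and $2^k\le|n|<2^{k+1}$, then $x$
lies in an interval $J$, $0<|J|\le2^{-k}$, on which $T^n$ is a translation
and for which
\begin{equation}\label{eq:shear}
\mu\{y\in J:\eta\le|\varphi^{(n)}(y)-\varphi^{(n)}(x)|\le b\}\ge\kappa|J|.
\end{equation}
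\end{definition}

\begin{theorem}\label{thm:crit}
Let $T$ be an ergodic IET. If $\varphi:I\to\R^\ell$ has small range and
shears, then $E(\varphi)$ is not discrete. If $\ell=1$, then $\varphi$ is
ergodic.
\end{theorem}

\begin{proof}
Suppose that $E(\varphi)$ has no non-zero element of norm at most $2b$.
Take $\eta$, $\kappa$, $G_k$ for this $b$ and for $\delta=(1-\theta)/8$.
By Lemma~\ref{lem:cover} there are disjoint sets $B_1,\dots,B_r$, of total
measure greater than $1/2$, each avoiding
$\ck=\{v:\eta/2\le|v|\le2b\}$. By Lebesgue's density theorem there are
$k_0$ and subsets $B_i'\subset B_i$, still of total measure greater than
$1/2$, such that $\mu(J\setminus B_i)<\kappa|J|/2$ for every interval $J$
which meets $B_i'$ and has $0<|J|\le2^{-k_0}$.

We claim that $W_k(B_i',\eta/2)\cap G_k=\emptyset$ for $k\ge k_0$. Let $x$
be a common point, $n$ its return time, and $J$ the interval in
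\eqref{eq:shear}. Both $J$ and $T^nJ$ meet $B_i'$. Hence a positive
measure set of the points $y$ in \eqref{eq:shear} lies in
$B_i\cap T^{-n}B_i$. For these points $\varphi^{(n)}(y)\in\ck$, because
$|\varphi^{(n)}(x)|<\eta/2$. This is impossible, and the claim follows.

The sets $W_k(B_i',\eta/2)$, $1\le i\le r$, are disjoint. So
Proposition~\ref{prop:ret} gives, for infinitely many $K$,
\[\frac{1-\theta}4K-O(1)\le\sum_{k<K}\mu(I\setminus G_k)
\le\frac{1-\theta}8K+o(K),\]
a contradiction. Finally, a non-discrete closed subgroup of $\R$ is $\R$.
\end{proof}

\section{Ergodicity of piecewise absolutely continuous cocycles}\label{sec:ac}

\subsection{Real cocycles}
A function $\psi:I\to\R^\ell$ is \emph{piecewise absolutely continuous}
if $I$ splits into finitely many intervals, not necessarily the exchanged
ones, on each of which $\psi$ is absolutely continuous. We put
$s(\psi)=\int_I\psi'\,d\mu$. Up to sign, this is the sum of the jumps of
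$\psi$ on $\R/\Z$. Let $\cd$ be the finite set of the endpoints of these
intervals and of the intervals $I_\alpha$.

For $0<\vep<1$ and $\eta>0$, let $G_k(\vep,\eta)$ be the set of $x$ such
that $\dist(T^ix,\cd)\ge2\vep2^{-k}$ for $|i|\le2^{k+1}$ and
\begin{equation}\label{eq:lin}
|\psi^{(n)}(x+t2^{-k})-\psi^{(n)}(x)-n2^{-k}t\,s(\psi)|\le\eta
\end{equation}
for $0\le t\le\vep$ and $|n|\le2^{k+1}$. For such $x$ and $n$, the map
$T^n$ is a translation on $[x,x+\vep2^{-k}]$.

\begin{lemma}\label{lem:lin}
If $T$ is ergodic, then
$\limsup_k\mu(I\setminus G_k(\vep,\eta))\le20\,\vep\,\#\cd$.
\end{lemma}

\begin{proof}
The condition on the distances fails on a set of measure at most
$(2^{k+2}+1)\,4\vep2^{-k}\#\cd$. Put
\[h_k=2^{-k}\max_{|n|\le2^{k+1}}|(\psi'-s(\psi))^{(n)}|.\]
By the ergodic theorem $h_k\to0$ almost everywhere. The $h_k$ are
dominated by constant multiples of ergodic averages of $|\psi'-s(\psi)|$,
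hence uniformly integrable, and so $\|h_k\|_1\to0$. Under the condition
on the distances, the left side of \eqref{eq:lin} is at most
$2^k\int_x^{x+\vep2^{-k}}h_k\,d\mu$. The integral of this bound in $x$ is
at most $\|h_k\|_1$, and Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:acshear}
If $T$ is ergodic, $\psi:I\to\R^\ell$ is piecewise absolutely continuous
and $s(\psi)\ne0$, then $\psi$ shears.
\end{lemma}

\begin{proof}
Choose $\vep<1$ with $20\,\vep\,\#\cd\le\delta$ and $3\vep|s(\psi)|\le b$.
Put $\eta=\vep|s(\psi)|/4$, $G_k=G_k(\vep,\eta)$ and
$J=[x,x+\vep2^{-k}]$. If $\vep/2\le t\le\vep$ and $2^k\le|n|<2^{k+1}$,
the linear term in \eqref{eq:lin} has norm between $2\eta$ and $8\eta$.
So \eqref{eq:shear} holds with $\kappa=1/2$.
\end{proof}

\begin{theorem}\label{thm:slope}
Let $T$ be a minimal IET satisfying \eqref{A}. Every piecewise absolutely
continuous $\varphi:I\to\R$ with zero mean and $s(\varphi)\ne0$ is
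ergodic.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:growth}, $T$ is ergodic and $\varphi$ has small range.
Apply Lemma~\ref{lem:acshear} and Theorem~\ref{thm:crit}.
\end{proof}

\subsection{Cocycles with values in $\R^\ell$}
Let $T$ be of periodic type. Let $\theta_1>\theta_2\ge\dots\ge\theta_g\ge0$
be the $g$ largest Lyapunov exponents of its periodic matrix, and put
$\theta_i=0$ for $i>g$. In \cite[Corollary 2.4, Theorem 3.5]{CF} it is
assumed that $\ell\theta_2<\theta_1$. The next condition is weaker, and in
genus two it holds for all $\ell$.

\begin{theorem}\label{thm:vector}
Suppose that $\theta_2+\dots+\theta_{\ell+1}<\theta_1$. Every piecewise
absolutely continuous $\varphi:I\to\R^\ell$ with zero mean is recurrent,
and $\R s(\varphi)\subset E(\varphi)$. Hence $\varphi$ is ergodic if and
only if its projection to $\R^\ell/\R s(\varphi)$ is ergodic.
\end{theorem}

\begin{proof}
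By \cite[Theorems 5.2 and C.6]{CF}, a real BV function with zero mean is
the sum of a function with ergodic sums $O(\log^Cn)$ and of a step
function with zero mean in the unstable space of the transposed periodic
matrix. By \cite[Proposition A.3]{CF}, a real Jordan basis
$h_2,h_3,\dots$ of the space of these step functions satisfies
$\|h_i^{(n)}\|_{\sup}\le n^{\theta_i/\theta_1+o(1)}$. So there are
$v_i\in\R^\ell$ such that every cube counted by $Z_N(x)$ lies in
\[N^{o(1)}[-1,1]^\ell+\sum_{i\ge2}N^{\theta_i/\theta_1+o(1)}[-v_i,v_i].\]
The volume of a Minkowski sum of segments is the sum of the absolute
values of the determinants of $\ell$ of them. Therefore
$Z_N\le N^{(\theta_2+\dots+\theta_{\ell+1})/\theta_1+o(1)}$. Thus $\varphi$
has small range and is recurrent.

Let $V$ be the identity component of $E(\varphi)$. Invariant functions of
$T_\varphi$ are $V$-periodic, so the projection of $\varphi$ to
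$\R^\ell/V$ has the discrete group of essential values $E(\varphi)/V$.
This projection has small range. If $s(\varphi)\notin V$, it also shears,
contrary to Theorem~\ref{thm:crit}. The last assertion holds because
invariant functions are $\R s(\varphi)$-periodic.
\end{proof}

\section{Ergodicity of cocycles with singularities}\label{sec:sing}

Put $u_0(t)=-\log t$ and $u_a(t)=t^{-a}$ for $0<a<1$. We consider
functions given on the interior of each $I_\alpha$ by
\begin{equation}\label{eq:sing}
\varphi(x)=\sum_{a\in\mathcal E}
\big(C^+_{\alpha,a}u_a(x-l_\alpha)+C^-_{\alpha,a}u_a(r_\alpha-x)\big)+\psi(x),
\end{equation}
where $\mathcal E\subset[0,1)$ is finite and $\psi$ is piecewise
absolutely continuous. Following \cite{FU}, the singularities are of
\emph{geometric type} if, for each $a$, one of the two coefficients $C^+$
at the points $0$ and $T^{-1}0$ vanishes, and one of the two coefficients
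$C^-$ at the points $1$ and $\widehat T^{-1}1$ vanishes. This is only a
normalization, since adding a coboundary moves a singularity from one
point of such a pair to the other.

\begin{theorem}\label{thm:sing}
For almost every IET $T$, every function \eqref{eq:sing} of geometric
type, with zero mean and with at least one non-zero coefficient
$C^\pm_{\alpha,a}$, is an ergodic cocycle.
\end{theorem}

The first derivative of $\varphi^{(n)}$ may be very large, or may vanish
through cancellations. The next lemma lets us use a higher derivative
instead. We write $D^j$ for the $j$-th derivative.

\begin{lemma}\label{lem:poly}
Given $j\ge1$ and $c,C,\vep,b>0$, there is $\eta>0$ with the following
property. Suppose that $F\in C^{j+1}([0,\vep])$, $F(0)=0$, and
\[|D^jF(0)|\ge c\Lambda,\qquad\sup|D^{j+1}F|\le C\Lambda\]
for some $\Lambda\ge1$. Then, for some $0<\tau\le\vep$, we have
$2\eta\le|F|\le b-\eta$ on a subinterval of $[0,\tau]$ of length
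$\tau/(4j^2)$.
\end{lemma}

\begin{proof}
Let $P$ be the Taylor polynomial of $F$ of degree $j$ at $0$, and let
$m(\tau)=\max_{[0,\tau]}|P|$. By the equivalence of norms on polynomials,
$m(\tau)\ge c'\Lambda\tau^j$ with $c'=c'(c,j)>0$. Put
$\tau_0=\min(\vep,c'/(4C))$. For $\tau\le\tau_0$ we have
$|F-P|\le C\Lambda\tau^{j+1}\le m(\tau)/4$ on $[0,\tau]$. Let
$\beta=\min(b/2,c'\tau_0^j)$ and choose $\tau\le\tau_0$ with
$m(\tau)=\beta$. By Markov's inequality for polynomials,
$|P'|\le2j^2\beta/\tau$ on $[0,\tau]$. So $|P|\ge\beta/2$ on a subinterval
of length $\tau/(4j^2)$, and there $\beta/4\le|F|\le5\beta/4$. Take
$\eta=\beta/8$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sing}]
Let $T$ be as in Proposition~\ref{prop:ae}. Let $a$ be the largest
exponent with a non-zero coefficient. Denote by $C_{\min}$ and $C_{\max}$
the extreme moduli of the non-zero numbers $C^\pm_{\alpha,a}$. We verify
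the assumptions of Theorem~\ref{thm:crit}.

\emph{Step 1: small range.} Replace $\varphi$ by $0$ within distance
$\rho$ of the endpoints of the $I_\alpha$ and subtract the mean. The
resulting function $\varphi_\rho$ satisfies $\var\varphi_\rho\le C/\rho$
and $\|\varphi-\varphi_\rho\|_1\le C\rho^{(1-a)/2}$. For $N$ as in
Theorem~\ref{thm:growth},
\[\int\max_{0\le n<N}|\varphi^{(n)}|\,d\mu\le CN^\theta/\rho+CN\rho^{(1-a)/2}.\]
The choice $\rho=N^{-(1-\theta)/2}$ shows that $\varphi$ has small range.

\emph{Step 2: choice of the scales.} Fix $\delta,b>0$. Choose $\vep_1$
such that $\{k:e_k<\vep_1\}$ has upper density at most $\delta$, and an
integer $L>8/\vep_1$. If $(k-L,k]$ is not good, more than half of its
elements lie in this set. Such $k$ have upper density at most $2\delta$.
So, outside a set of upper density at most $4\delta$, both $(k-L,k]$ and
$(k-2L-1,k-L-1]$ are good. Put $R=2^{2L+1}$. For these $k$,
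Lemma~\ref{lem:hit} gives $\max\cp_{2^{k-L}}\le R2^{-k}$, and then
\begin{equation}\label{eq:near}
\begin{gathered}
\text{every orbit segment of length $2^k$ enters each $I_\alpha$ within}\\
\text{distance $R2^{-k}$ of $l_\alpha$, and also within distance $R2^{-k}$ of $r_\alpha$.}
\end{gathered}
\end{equation}
Discarding a further set of upper density at most $\delta$, we may assume
that (b) and (c) of Proposition~\ref{prop:ae} hold with the constants $2R$
and some $\vep_2\le1$. For the discarded $k$ we put $G_k=\emptyset$.

\emph{Step 3: choice of the points.} Let $M\ge1$ and $\vep=M^{-1/2}/2$.
Consider the condition
\begin{equation}\label{eq:M}
\sum_{|i|\le2^{k+1}}\big(2^k\dist(T^ix,\cd)\big)^{-2}\le M .
\end{equation}
Each term, truncated at the height $M$, has integral $O(M^{1/2}2^{-k})$.
So \eqref{eq:M} fails on a set of measure $O(M^{-1/2})$, uniformly in $k$.
Let $G_k$ be the set of points of $G_k(\vep,\eta)$, defined for $\psi$,
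which satisfy \eqref{eq:M}. By Lemma~\ref{lem:lin} we can fix $M$ so that
$\mu(I\setminus G_k)\le\delta$ for all large $k$ not discarded, whatever
the value of $\eta$. This value will be chosen in Step 5.

\emph{Step 4: a large derivative.} Let $x$ satisfy \eqref{eq:M} and let
$2^k\le|n|<2^{k+1}$. Put $\varphi_0=\varphi-\psi$ and
\[F(t)=\varphi_0^{(n)}(x+t2^{-k})-\varphi_0^{(n)}(x)+n2^{-k}t\,s(\psi),
\qquad0\le t\le\vep .\]
Let $i$ run over the $|n|$ times which enter the sum $\varphi^{(n)}$.
Write $T^ix\in I_{\alpha_i}$, $t_i^+=2^k(T^ix-l_{\alpha_i})$ and
$t_i^-=2^k(r_{\alpha_i}-T^ix)$. By \eqref{eq:M},
\begin{equation}\label{eq:t}
t_i^\pm\ge2\vep,\qquad\sum_i\big((t_i^+)^{-2}+(t_i^-)^{-2}\big)\le2M .
\end{equation}
Since $D^ju_a(t)=(-1)^j\gamma_jt^{-a-j}$ with $\gamma_j>0$, for each
fixed $j\ge2$ we get
\begin{gather*}
\sup|D^{j+1}F|=O(2^{ka}),\qquad
|D^jF(0)|=\gamma_j2^{ka}|\Sigma_j|+o(2^{ka}),\\
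\Sigma_j=\sum_i\Big((-1)^jC^+_{\alpha_i,a}(t_i^+)^{-a-j}
+C^-_{\alpha_i,a}(t_i^-)^{-a-j}\Big).
\end{gather*}
The term $o(2^{ka})$ comes from the smaller exponents. By \eqref{eq:t} both
estimates are uniform in $x$ and $n$.

For each sign $\pm$, among the terms of $\Sigma_j$ of this type with a
non-zero coefficient, call \emph{principal} one for which $t_i^\pm$ is
smallest. There are one or two principal terms. Let $t_*$ be the least of
their values $t_i^\pm$. By \eqref{eq:near}, $t_*\le R$. Every other
non-zero term has
\[t_i^\pm\ge t_*+\vep_2\ge(1+\vep_2/R)t_* .\]
This is obvious if $t_i^\pm>2R$. Otherwise it follows from (b) or (c),
whose exceptional cases are excluded by the geometric type. By
\eqref{eq:t}, the non-principal terms contribute at most
\[2MC_{\max}R^2(1+\vep_2/R)^{2-j}\,t_*^{-a-j}.\]
This is at most $\frac12C_{\min}t_*^{-a-j}$ for $j\ge j_0$, where
$j_0\ge2$ does not depend on $k$, $x$, $n$. For one $j\in\{j_0,j_0+1\}$
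the principal terms have the same sign, and then
$|\Sigma_j|\ge\frac12C_{\min}R^{-a-j}$.

\emph{Step 5: conclusion.} For large $k$, Lemma~\ref{lem:poly} applies to
$F$ with $\Lambda=2^{ka}$, with this $j$, and with constants independent
of $k$, $x$, $n$. Let $\eta$ be the smaller of the numbers it provides for
$j_0$ and $j_0+1$. If $x\in G_k$, then by \eqref{eq:lin}
\[|\varphi^{(n)}(x+t2^{-k})-\varphi^{(n)}(x)-F(t)|\le\eta .\]
So \eqref{eq:shear} holds with $J=[x,x+\tau2^{-k}]$ and
$\kappa=1/(4(j_0+1)^2)$. We put $G_k=\emptyset$ for the finitely many
remaining $k$. Then $\limsup\frac1K\sum_{k<K}\mu(I\setminus G_k)\le6\delta$.
As $\delta$ is arbitrary, $\varphi$ shears.
\end{proof}

\begin{remark}
Properties (b) and (c) serve only to exclude cancellations. If the
non-zero coefficients $C^\pm_{\alpha,a}$ of the leading exponent have the
same sign, one can take $j=2$ in Step 4. For such cocycles the theorem
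therefore holds also over every IET of periodic type.
\end{remark}

\section{Ergodicity of extensions of multivalued Hamiltonian flows}\label{sec:flow}

\subsection{Reduction to a skew product}
Let $(\phi_t)$ be a multivalued Hamiltonian flow on a compact surface $M$
with area form $\omega$. We assume that the fixed points are centers and
\emph{perfect} saddles, and that all saddle connections are loops. A
saddle is perfect of multiplicity $m\ge2$ if, in some smooth local
coordinate $z$, the Hamiltonian is $\operatorname{Im}z^m$. Non-degenerate
saddles are those with $m=2$.

Let $\ct$ be a minimal component. As in \cite[Section 6.2]{CF}, choose a
transversal in $\ct$ whose ends lie on an incoming and on an outgoing
separatrix, and identify it with $I$. After normalizing $\omega$, the
return map is an IET $T$. The interior endpoints of the $I_\alpha$ are
$T^{-1}0$ and the first backward intersections of incoming separatrices
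with $I$. For $f:M\to\R$ consider the flow on $\ct\times\R$
\[\Phi^f_t(x,y)=\Big(\phi_tx,\ y+\int_0^tf(\phi_sx)\,ds\Big).\]
It is a special flow over $T_{\varphi_f}$, where $\varphi_f(x)$ is the
integral of $f$ along the orbit of $x$ until its first return to $I$. So
$(\Phi^f_t)$ is ergodic if and only if $\varphi_f$ is. Moreover
$\int_I\varphi_f\,d\mu=\int_\ct f\omega$. As in \cite{FU,BFT}, a statement
holds for \emph{almost every flow} if it holds whenever $T$ belongs to a
suitable set of full measure.

Much finer versions of the next lemma are due to Fr\k{a}czek and Kim
\cite{FK}. We include the short computation that we need.

\begin{lemma}\label{lem:saddle}
Let $f\in C^{\bar m}(M)$, where $\bar m$ is the largest multiplicity of a
saddle in $\overline\ct$. Then $\varphi_f$ has the form \eqref{eq:sing} and
is of geometric type. If $f$ does not vanish at some saddle in
$\overline\ct$, then $\varphi_f$ is unbounded.
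\end{lemma}

\begin{proof}
Orbits starting close to one side of an endpoint of $I_\alpha$ cross
finitely many sectors of a single saddle before returning. The rest of the
orbit contributes a $C^1$ function. By the choice of the transversal, no
sector is crossed on the right of $T^{-1}0$ or on the left of $1$. This
will give the geometric type.

In a sector use the coordinate $\zeta=z^m=u+iv$, which ranges in a
half-plane, and let $V$ be the density of $\omega$ in the coordinate $z$.
The orbits are the lines $v=\mathrm{const}$, and $|v|$ is the distance from
the initial point to the endpoint. The sector contributes
\[m^{-2}\int_{-u_0}^{u_0}(fV)(z)\,|\zeta|^{2/m-2}\,du .\]
Write $fV=\sum_{k\le m-2}P_k+Q$, where $P_k$ is a homogeneous polynomial
of degree $k$, $Q=O(|z|^{m-1})$ and $DQ=O(|z|^{m-2})$. The $v$-derivative
of the integrand given by $Q$ is $O(|\zeta|^{1/m-2})$. So the contribution
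of $Q$ has derivative $O(|v|^{1/m-1})$ and is absolutely continuous. The
integrand $K$ given by $P_k$ is homogeneous in $(u,v)$ of degree $-1-a$,
where $a=1-(k+2)/m\in[0,1)$. Hence
\[\int_{-u_0}^{u_0}\partial_vK\,du
=|v|^{-1-a}\int_\R\partial_vK(u,\pm1)\,du+O(1),\]
and $P_k$ contributes a multiple of $u_a(|v|)$ plus a Lipschitz function.

If $f\ne0$ at the saddle, then $|f|$ is bounded below near it, while the
crossing times tend to infinity. So $\varphi_f$ is unbounded.
\end{proof}

\subsection{Ergodic extensions}
Suppose that the saddles are non-degenerate and that $f$ is smooth and
vanishes at the saddles in $\overline\ct$. Denote by $\partial_\ct f$ the
sum, over the loops in $\partial\ct$, of the integrals
$\int_\R f(\phi_tx)\,dt$ along the loop, each taken with the sign of its
orientation. By \cite[Theorem 6.7]{CF}, $\varphi_f$ is then piecewise
absolutely continuous and $|s(\varphi_f)|=|\partial_\ct f|$.

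\begin{theorem}\label{thm:flow}
Let $\int_\ct f\omega=0$.
\begin{itemize}
\item[(i)] Suppose that the saddles are non-degenerate and $T$ satisfies
\eqref{A}. If $f$ is smooth, vanishes at the saddles in $\overline\ct$, and
$\partial_\ct f\neq0$, then $(\Phi^f_t)$ is ergodic on $\ct\times\R$.
\item[(ii)] For almost every flow with perfect saddles, $(\Phi^f_t)$ is
ergodic on $\ct\times\R$ for all $f\in C^{\bar m}(M)$ such that $\varphi_f$
is unbounded. In particular this holds if $f$ does not vanish at some
saddle in $\overline\ct$.
\end{itemize}
\end{theorem}

\begin{proof}
Part (i) follows from Theorem~\ref{thm:slope}. Part (ii) follows from
Lemma~\ref{lem:saddle} and Theorem~\ref{thm:sing}.
\end{proof}

\begin{remark}
In \cite[Theorem 6.10]{CF}, part (i) is obtained for $T$ of periodic type
and for $f$ vanishing together with $f'$ and $f''$ at the fixed points.
Under the hypotheses of the conjecture in \cite[Section 2]{BFT}, $f$ has
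zero mean and, as explained there, $\varphi_f$ has non-trivial logarithmic
singularities. So (ii) proves this conjecture for almost every flow. It
also shows that, of the vanishing conditions in the conjecture, only that
of the mean is needed.
\end{remark}

\section{Examples of non-ergodic extensions}\label{sec:ex}

\begin{theorem}\label{thm:ex}
There is a minimal and uniquely ergodic exchange of eight intervals of
$[0,1)$, with $\min\cp_n\ge c/(n\log^2n)$ for some $c>0$ and all $n\ge2$,
over which the cocycle $x-1/2$ is not ergodic.
\end{theorem}

The base is a two-point extension of a rotation, of the kind introduced
by Veech \cite{Ve69}. At level $k$ the two sheets are joined by a slit
which is crossed with probability of order $1/k$. These probabilities have
infinite sum, which makes the base ergodic. A crossing reflects the path of
the cocycle with an error of order $1/k$, and the expected errors have
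finite sum.

\subsection{Construction}
Let $\alpha=[0;a_1,a_2,\dots]$ with $a_1=101$ and $a_k=100+4k$ for $k\ge2$.
It is convenient to set also $a_0=90$, so that $a_{k+1}\ge a_k+3$ for all
$k\ge0$. Let $q_{-1}=0$, $q_0=1$, $q_{k+1}=a_{k+1}q_k+q_{k-1}$. All $q_k$,
$k\ge0$, are odd. Put $\delta_k=\|q_k\alpha\|$, where $\|\cdot\|$ is the
distance to $\Z$. Recall that $q_k\alpha\equiv(-1)^k\delta_k$ modulo $1$,
that $1/(2q_{k+1})<\delta_k<1/q_{k+1}$, and that $\|i\alpha\|\ge\delta_k$
for $0<|i|<q_{k+1}$. Define
\[w_k=\delta_k-\delta_{k+1}+\delta_{k+2}-\cdots,\qquad
L_k=(-w_k,w_k)\subset\T=\R/\Z .\]
Then $0.99\,\delta_k<w_k<\delta_k$, $w_k+w_{k+1}=\delta_k$, and for $l\le k$
\begin{equation}\label{eq:w}
(-1)^lw_l\equiv(q_l+\dots+q_{k-1})\alpha+(-1)^kw_k .
\end{equation}

On $X=\T\times\{\pm1\}$ let
\[S(x,\vs)=\begin{cases}(x+\alpha,-\vs)&\text{if }x+\alpha\in[-w_0,w_0),\\
(x+\alpha,\vs)&\text{otherwise.}\end{cases}\]
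Let $\psi(x)\in[-1/2,1/2)$ be the representative of $x\in\T$, and put
\[\varphi(x,\vs)=\psi(x)+\vs/2 .\]
The map $(1+\varphi)/2$ identifies $X$ with $[0,1)$. It turns $S$ into an
exchange of eight intervals and $\varphi$ into $2(x-1/2)$. So we have to
study $\varphi$ over $S$.

\begin{lemma}\label{lem:arith}
\begin{itemize}
\item[(a)] If $|i|<q_{k+1}-q_k$ and $\|i\alpha\|<2\delta_k$, then
$i\in\{0,\pm q_k\}$.
\item[(b)] If $x\in L_k$, $l\le k$ and $|j|<q_l+\dots+q_k$, then
$x+j\alpha\in L_l$ if and only if $x-j\alpha\in L_l$.
\item[(c)] If $x\in L_k$ and $|j|\le q_k$, then
$\psi(x+j\alpha)+\psi(x-j\alpha)=2\psi(x)$.
\item[(d)] The IET $S$ satisfies $\min\cp_n\ge c/(n\log^2n)$ for $n\geq 2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $i\neq0$, then $\|(i\pm q_k)\alpha\|<\delta_k$ for one of the signs,
so $i\pm q_k=0$.

(b) Suppose that $(-1)^lw_l\in L_k+j\alpha$. By \eqref{eq:w}, the integer
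$i=q_l+\dots+q_{k-1}-j$ satisfies $(-1)^ki\alpha\in(-2w_k,0)$ modulo $1$.
By (a), $i=-q_k$, so $j=q_l+\dots+q_k$, which is excluded. By symmetry, the
arc $L_k+j\alpha$ contains neither endpoint of $L_l$. So $x+j\alpha\in L_l$
is equivalent to $j\alpha\in L_l$, and this condition is even in $j$.

(c) Since $q_k$ is odd, $\|j\alpha-1/2\|\ge1/(2q_k)-\delta_k>w_k$. Hence
$\psi(x\pm j\alpha)=\psi(x)\pm\psi(j\alpha)$.

(d) Let $k\geq 0$ be minimal with $4n\le q_{k+1}$. By \eqref{eq:w}, for
$|j|\le2n$ we have $2w_0-j\alpha\equiv i\alpha\pm2w_{k+1}$ with
$|i|<q_{k+1}$. Hence
\begin{equation}\label{eq:far}
\|2w_0-j\alpha\|\ge\min(2w_{k+1},\delta_k-2w_{k+1})\ge\delta_{k+1}.
\end{equation}
The endpoints of $\cp_n$ project to points $\pm w_0-j\alpha$ and
$1/2-j\alpha$ with $0\le j\le n$. The difference of two distinct such
points is a multiple $j\alpha$ with $0<|j|\le n$, or else it or its double
is, up to sign, of the form in \eqref{eq:far}. So their distance is at
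least $\delta_{k+1}/2$. It remains to note that $q_k<4n$ and $k=O(\log n)$,
so that $q_{k+2}=O(n\log^2n)$.
\end{proof}

\subsection{Ergodicity of the base}
In what follows we disregard the orbits of $0$, $1/2$ and $\pm w_0$ under
the rotation. Ergodic sums of functions on $\T$ refer to the rotation.

The set $L_k\setminus L_{k+1}$ consists of two arcs, $A_k$ and
$A_k+q_k\alpha$, of length $w_k-w_{k+1}<\delta_k$. Consider the towers and
the signs
\[E_k=\bigcup_{0\le j<q_k}(A_k+j\alpha),\qquad
\rho_k=\prod_{l<k}(1-2\chi_{E_l}).\]
The measure $\vep_k$ of $E_k$ lies between $1/(3a_{k+1})$ and $1/a_{k+1}$,
and $\var\rho_k\le4(q_0+\dots+q_{k-1})\le5q_{k-1}$. Exactly one of the
points $x$, $x-\alpha$ lies in $E_l$ if and only if
$x\in L_l\setminus L_{l+1}$. Therefore
\begin{equation}\label{eq:rho}
\rho_k(x)=-\rho_k(x-\alpha)\iff x\in L_0\setminus L_k .
\end{equation}

\begin{lemma}\label{lem:base}
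The map $S$ is uniquely ergodic. Moreover, with $v_k=80q_k/a_k$, we have
$80q_{k-1}\le v_k\le q_k$ and
\begin{align}
\rho_k^{(n)}&\ge\lfloor n/q_k\rfloor v_k-3q_{k-1}&&\text{for }n\ge0,\label{eq:low1}\\
\rho_{k+1}^{(n)}&\ge q_k&&\text{for }n\ge q_{k+1}/2.\label{eq:low2}
\end{align}
\end{lemma}

\begin{proof}
Let $f:\T\to[-1,1]$ have bounded variation. Put $c_k=\int f\rho_k$ and
$V_k=\var f+5q_{k-1}$. The Denjoy--Koksma inequality gives
$|(f\rho_k)^{(q_k)}-q_kc_k|\le V_k$. Since
$c_{k+1}=c_k-2\int_{A_k}(f\rho_k)^{(q_k)}$, it follows that
\begin{equation}\label{eq:rec}
|c_{k+1}-(1-2\vep_k)c_k|\le2\vep_kV_k/q_k .
\end{equation}
As $\sum\vep_k=\infty$ and $V_k/q_k\to0$, we get $c_k\to0$. Hence
$(f\rho_k)^{(q_k)}/q_k\to0$ uniformly.

If $S$ is not ergodic, it has an invariant function $\vs\,e(x)$ with
$e:\T\to\{\pm1\}$. By \eqref{eq:rho}, the function $e\rho_k$ changes sign
along an orbit only at visits to $L_k$. So $|(e\rho_k)^{(q_k)}|=q_k$
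outside a set of measure at most $2q_kw_k\to0$. Comparing with $f$, we get
$\|e-f\|_1\ge1$ for every $f$ as above, which is absurd. Thus $S$ is
ergodic. Any invariant measure projects to the Lebesgue measure on $\T$,
hence is absolutely continuous. So $S$ is uniquely ergodic.

Now take $f=1$. Then $c_0=90/a_0$. If $c_k\ge90/a_k$, then
$V_k/q_k\le5/a_k\le c_k/2$, and \eqref{eq:rec} gives
\[c_{k+1}\ge c_k(1-3/a_{k+1})\ge c_ka_k/a_{k+1}\ge90/a_{k+1}.\]
Consequently $\rho_k^{(q_k)}\ge85q_k/a_k\ge v_k$ for all $k$. An orbit
segment of length $n\le q_{k+1}$ visits each level of $E_k$ at most once.
For such $n$,
\begin{equation}\label{eq:low3}
\rho_{k+1}^{(n)}\ge\rho_k^{(n)}-2q_k\ge\lfloor n/q_k\rfloor v_k-3q_k\ge-3q_k .
\end{equation}
Cutting an orbit into blocks of length $q_{k+1}$ and a remainder, we obtain
\eqref{eq:low1} for $k+1$. For $k=0$ it is trivial. If
$q_{k+1}/2\le n\le q_{k+1}$, then $\lfloor n/q_k\rfloor\ge a_k/2$, and
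\eqref{eq:low2} follows from \eqref{eq:low3}. For larger $n$ it follows from
\eqref{eq:low1}.
\end{proof}

\subsection{Reflections}
Fix an orbit $(x_n,\vs_n)_{n\in\Z}$ of $S$. Define $H$ and $\Psi$ on $\Z$
by $H(0)=\Psi(0)=0$ and
\[H(n+1)-H(n)=\vs_n,\qquad
\Psi(n+1)-\Psi(n)=\tfrac12\big(\psi(x_n)+\psi(x_{n+1})\big).\]
Call $m\in\Z$ a \emph{$k$-mirror} if $x_m\in L_k$. By \eqref{eq:rho}, the
sign $\vs_n\rho_k(x_n)$ changes between $n-1$ and $n$ exactly when $n$ is a
$k$-mirror. Put
\[Y_l=\bigcup_{|j|<q_l}(L_l+j\alpha),\qquad
\Delta_k=\sum_{l<k}\frac4{a_{l+1}}\chi_{Y_l},\qquad\Delta=\lim_k\Delta_k .\]
The measure of $Y_l$ is at most $4/a_{l+1}$. So $\Delta$ is integrable, and
finite almost everywhere.

If $m$ is a $k$-mirror and $|j|\le q_k$, then
\begin{equation}\label{eq:mirror}
\begin{gathered}
H(m+j)=H(m-j),\qquad\Delta_k(x_{m+j})=\Delta_k(x_{m-j}),\\
|\Psi(m+j)-\Psi(m-j)|\le2/a_{k+1}.
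\end{gathered}
\end{equation}
Indeed, Lemma~\ref{lem:arith}(b) with $l=0$ gives
$\vs_{m+i}=-\vs_{m-i-1}$ for $0\le i<q_k$, whence the first equality. For
$l<k$, whether $x_{m+j}\in Y_l$ depends only on the $l$-mirrors at distance
less than $q_k+q_l$ from $m$. By (b) these are placed symmetrically about
$m$, whence the second equality. Finally, (c) gives
$\Psi(m+j)-\Psi(m-j)=2j\psi(x_m)$, and $q_kw_k\le1/a_{k+1}$.

\begin{proposition}\label{prop:fold}
There is $C$, independent of the orbit, such that for all $p,p'\in\Z$
\[|\Psi(p')-\Psi(p)|\le C|H(p')-H(p)|^{1/2}+\Delta(x_p)+\Delta(x_{p'}).\]
\end{proposition}

\begin{proof}
We prove by induction on $k$ that the inequality holds, with $\Delta_k$ in
place of $\Delta$, if $p<p'$ and $(p,p')$ contains no $k$-mirror. This
suffices, because a bounded interval contains no $k$-mirror for large $k$.

If $(p,p')$ contains no $k$-mirror, then $p'-p\le q_{k+2}$, since $L_k$ is
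longer than $2/q_{k+2}$. The Denjoy--Koksma inequality and the Ostrowski
expansion of $p'-p$ then give
\[|\Psi(p')-\Psi(p)|\le C_0(k+1)^2 .\]
Choose $C\ge C_0$ such that $C_0(k+2)^2\le C(v_k/2)^{1/2}$ for all $k\ge0$.
For $k=0$ we have $|H(p')-H(p)|=p'-p\ge1$, and the claim holds.

Assume the claim for $k$, and let $(p,p')$ contain no $(k+1)$-mirror. By
the choice of $C$, we are done whenever
\begin{equation}\label{eq:long}
|H(p')-H(p)|\ge v_k/2 .
\end{equation}
We have $H(p')-H(p)=\pm\rho_{k+1}^{(p'-p)}(x_p)$. So \eqref{eq:long} follows
from \eqref{eq:low2} if $p'-p\ge q_{k+1}/2$.

Suppose that $p'-p<q_{k+1}/2$. We may assume that $(p,p')$ contains a
$k$-mirror. It is equal to $m$ or to $m+q_k$ for some $m$ with $x_m\in A_k$.
Both these integers are $k$-mirrors. By Lemma~\ref{lem:arith}(a), and since
$L_k$ is shorter than $2\delta_k$, there is no other $k$-mirror at distance
less than $q_{k+1}-q_k$ from $m$. We distinguish three cases.

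\emph{Case 1: $p\le m-q_k$ and $p'\ge m+2q_k$.} By \eqref{eq:mirror},
$H(m+2q_k)=H(m)$. The sign $\vs_n\rho_k(x_n)$ takes the same value for
$p\le n<m$ and for $m+q_k\le n<p'$. Hence, by \eqref{eq:low1},
\[|H(p')-H(p)|\ge\rho_k^{(m-p)}(x_p)+\rho_k^{(p'-m-2q_k)}(x_{m+2q_k})
\ge v_k-6q_{k-1},\]
which gives \eqref{eq:long}.

\emph{Case 2: $p'<m+2q_k$.} Move each point $n\in\{p,p'\}$ as follows. If
$n\le m$, leave it in place. If $m<n\le m+q_k$, reflect it in $m$. If
$n>m+q_k$, reflect it in $m+q_k$ and then in $m$. The two new points lie in
$[\min(p,m-q_k),m]$, so no $k$-mirror lies strictly between them, and the
induction hypothesis applies to them. By \eqref{eq:mirror}, a move does not
change $H$ or $\Delta_k$, and it changes $\Psi$ by at most $4/a_{k+1}$. A
point $n$ is moved only if $x_n\in Y_k$. This gives the inequality with
$\Delta_{k+1}$.

\emph{Case 3: $p>m-q_k$.} This is symmetric to Case 2, the points being
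moved into $[m+q_k,\max(p',m+2q_k)]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ex}]
An IET which is ergodic for the Lebesgue measure is minimal (see for
example \cite{BTW}). In view of Lemmas~\ref{lem:arith}(d) and
\ref{lem:base}, it remains to show that $\varphi$ is not ergodic.

Consider the cocycle $\bar\varphi=(\psi,\vs):X\to\R^2$. Its $n$-th sum at
$(x_0,\vs_0)$ is $\big(\Psi(n)+\frac12(\psi(x_0)-\psi(x_n)),H(n)\big)$. Choose
$C_1$ so that $B=\{(x,\vs):\Delta(x)\le C_1\}$ has positive measure. By
Proposition~\ref{prop:fold}, almost everywhere on $B\cap S^{-n}B$ the sum
$\bar\varphi^{(n)}$ belongs to the closed set
\[\Gamma=\{(u,h)\in\R\times\Z:|u|\le C|h|^{1/2}+2C_1+1\}.\]
So $E(\bar\varphi)\subset\Gamma$. Being a group, $E(\bar\varphi)$ is then
contained in $\{0\}\times\Z$. The set
\[\ck=\{(u,h)\in\Gamma:1/8\le u+h/2\le3/8\}\]
is compact and disjoint from $\{0\}\times\Z$. By Lemma~\ref{lem:cover}, some
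$B'\subset B$ of positive measure avoids $\ck$ for the cocycle
$\bar\varphi$. Then $B'$ avoids $[1/8,3/8]$ for the cocycle $\varphi$. Thus
$1/4\notin E(\varphi)$.
\end{proof}

\subsection{A smooth model}
The condition on $T$ cannot be dropped from Theorem~\ref{thm:flow}(i)
either.

\begin{corollary}
On a surface of genus two there is a multivalued Hamiltonian flow with
non-degenerate fixed points, whose only saddle connections are two loops
and which is ergodic on its minimal component $\ct$, together with a smooth
function $f$ vanishing near the fixed points, such that
$\int_\ct f\omega=0$, $\partial_\ct f\ne0$, and $(\Phi^f_t)$ is not ergodic
on $\ct\times\R$.
\end{corollary}

\begin{proof}
Take two copies of the torus $\T\times[0,1]/(x,1)\sim(x+\alpha,0)$ and glue
them crosswise along the slit $L_0\times\{0\}$. This is a translation
surface of genus two, and $S$ is the return map of its vertical flow to the
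two circles at height $1/2$. The local construction of
\cite[Section 7.1]{CF} turns the two cone points into non-degenerate
saddles and inserts saddle loops in prescribed small discs, without changing
the return map. We insert one loop in each sheet, both with the same
orientation, with incoming separatrix passing through $x=1/2$. By
\eqref{eq:far}, the orbits of $w_0$, $-w_0$ and $1/2$ are distinct, so there
are no other saddle connections.

Only the orbits on one side of $x=1/2$ travel along the loop. Take a small
flow box around a point of each loop. In it let $f_1$ be the product of a
bump function of time and a bump function of the transverse coordinate which
is constant near the loop. Then $\varphi_{f_1}$ is smooth except at $x=1/2$
and is constant near this point on either side. We normalize $f_1$ so that
the jump of $\varphi_{f_1}$ is $-1$, like that of $\varphi$. Then
$\varphi-\varphi_{f_1}$ is smooth on both circles. So it is equal to
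$\varphi_{f_2}$ for a smooth $f_2$ supported in thin bands above the circles.
For $f=f_1+f_2$ we have $\varphi_f=\varphi$, $\int_\ct f\omega=0$ and
$|\partial_\ct f|=2$. The flow $(\Phi^f_t)$ is a special flow over
$S_\varphi$, so it is not ergodic.
\end{proof}

\appendix
\section{Spacing and deviation: proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Let $J$ be an atom of $\cp_{2^k}$, and let $V_i$ be the set of points whose
first entrance to $J$ occurs at time $i\ge0$. By minimality the $V_i$ form a
partition of $I$. Moreover $TV_{i+1}\subset V_i$, and $V_i$ is a union of
atoms of $\cp_{2^k+i}$. Suppose that $V_{2^l}\ne\emptyset$. Then for
$k<j\le l$ and $2^{j-2}<i\le2^{j-1}$ the set $V_i$ is non-empty, so
$\mu(V_i)\ge\min\cp_{2^j}$. Summing, we get $1\ge(e_{k+1}+\dots+e_l)/4$, a
contradiction. Hence $V_i=\emptyset$ for $i\ge2^l$, which is the first
assertion.

If $J'$ is an atom of $\cp_{2^{l+1}}$ and $0\le i<2^l$, then $T^iJ'$ lies in
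a single atom of $\cp_{2^k}$. For some such $i$ this is the shortest atom,
so $|J'|\le2^{-k}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
There is $0<\vep\le1$ such that $\sum_{k<K}e_k\ge\vep K$ for infinitely many
$K$. Take a large such $K$ and fix an integer $L\ge16/\vep$. Consider the
intervals $(k,k+L]\subset(0,K]$ with $k=L,2L,\dots$. Those which are not good
contribute at most $4K/L\le\vep K/4$ to the sum, and each good one at most
$L$. So at least $\vep K/(2L)$ of them are good. Keeping every other one, we
obtain good intervals $(k_i,k_i+L]$, $1\le i\le2G$, with
$k_{i+1}\ge k_i+2L$ and $G\ge\vep K/(10L)$. Put $m_i=2^{k_i-1}$ and
$n_i=2^{k_i+L+1}$, so that $2n_{i-1}\le m_i$.

Assume that $\var\varphi\le1$. By Lemma~\ref{lem:hit},
$\max\cp_{n_G}\le2^{-k_G}\le2^{-G}$. Replace $\varphi$ on each atom of
$\cp_{n_G}$ by its supremum and subtract the mean. The resulting function
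$F_G$ satisfies $|F_G|\le1$ and $\varphi\le F_G+2^{-G}$. For $G<i\le2G$ put
\[F_i=F_{i-1}^{(n_i)}/n_i .\]
By induction, $F_i$ has zero mean and is constant on the atoms of
$\cp_{2n_i}$. The function $F_{i-1}^{(m_i)}$ has zero mean and is constant on
the atoms of $\cp_{2^{k_i}}$, so it is non-positive on one of them. By
Lemma~\ref{lem:hit}, every orbit enters this atom before time $n_i/2$. Thus
every orbit segment of length $n_i$ contains a block of length $m_i$ on which
the sum of $F_{i-1}$ is non-positive. It follows that
\[\max F_i\le(1-m_i/n_i)\max F_{i-1}=(1-2^{-L-2})\max F_{i-1}.\]
The function $F_{2G}$ is a convex combination of the functions
$F_G\circ T^j$ with $0\le j\le2^{K+2}$, and
$|F_G^{(n)}\circ T^j-F_G^{(n)}|\le2j$. Therefore
\[\varphi^{(n)}\le n\big(2^{-G}+(1-2^{-L-2})^G\big)+2^{K+3}.\]
For $n\le N=4^K$ and large $K$ this is at most $N^\theta$, with $\theta<1$
depending only on $\vep$. The same applies to $-\varphi$. In particular every
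invariant probability measure integrates all BV functions with zero mean to
zero, and so equals $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ae}]
The statement is insensitive to rescaling $\lambda$, and Keane's condition
holds almost everywhere. We use the zippered rectangles construction
\cite{Ve82,Vi}. To $(\pi,\lambda)$ and a vector $\tau$ in an open cone it
associates a translation surface $S$ with a finite set $\Sigma$ of singular
or marked points, and $(\lambda,\tau)$ are period coordinates on the stratum.
The interval $I$ is a horizontal segment in $S$, the vertical flow returns to
it as $T$, and each $l_\alpha$ and $r_\alpha$ is joined to $\Sigma$ by a
vertical segment. Let $\mathbf g$ multiply horizontal lengths by $2$ and
vertical lengths by $1/2$. By \cite{Ma,Ve82}, $\mathbf g$ preserves a finite
measure in the Lebesgue class on the surfaces of area one.

Let $b_R(S)$ be the least modulus of the horizontal part of the holonomy,
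among paths of length at most $R$ with ends in $\Sigma$ and non-zero
holonomy. Such paths represent finitely many relative homology classes. For
almost every $S$ no non-zero class has vertical holonomy vector, so
$b_R(S)>0$. By Birkhoff's theorem the set $\{k:b_R(\mathbf g^kS)<\vep\}$ has
a density for almost every $S$. This density is monotone in $\vep$, and its
integral tends to $0$ with $\vep$. So it tends to $0$ for almost every $S$
and all $R$. By Fubini's theorem, almost every $\lambda$, suitably rescaled,
has a suspension $S$ with this property. Below $C$ depends only on $S$.

Follow the shortest atom of $\cp_{2^k}$ and join its two ends to $\Sigma$ by
vertical paths, of length at most $C2^k$. The resulting path has bounded
length on $\mathbf g^kS$, and there its horizontal holonomy is $e_k\neq0$.
Hence $e_k\ge b_C(\mathbf g^kS)$, which gives (a).

In the situation of (b), go vertically from $\Sigma$ to $l_\alpha$,
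horizontally to $x$, along the orbit to $T^mx$, horizontally to $l_\beta$,
and vertically to $\Sigma$. On $\mathbf g^kS$ this path has length at most
$2R+C$ and horizontal holonomy $2^k(u-v)$. So
\[2^k|u-v|\ge b_{2R+C}(\mathbf g^kS),\]
provided that the holonomy is non-zero. If $m$ exceeds some $m_0=m_0(S)$,
its vertical part is non-zero. If $m\le m_0$ and $k$ is large, then $T^m$ is
a translation on $[l_\alpha,x]$, so $v-u=T^ml_\alpha-l_\beta$. By Keane's
condition this vanishes only if $m=1$ and $Tl_\alpha=l_\beta=0$. This proves
(b). The proof of (c) is the same, with $\widehat T$ in place of $T$.
\end{proof}

\begin{remark}
The path used for (a) has length at most $2^je_k+C2^{-j}$ on
$\mathbf g^{k+j}S$. If \eqref{A} fails, then $e_k\to0$ along a set of density
one, and so the Teichm\"uller geodesic of $S$ is divergent on average. On any
translation surface, the directions with this property form a set of
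Hausdorff dimension at most $1/2$ \cite{AS}. So Theorem~\ref{thm:slope}
applies in all directions outside a set of dimension at most $1/2$, for
transversals with ends on separatrices.
\end{remark}

\end{document}
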